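\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\la}[1]{\langle\lambda,#1\rangle}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\parskip0.2cm

\title{Optimal small divisor conditions for the linearization of Nambu structures and vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The analytic linearization of a Nambu singularity of Type 2 is a small divisor problem, equivalent to the Poincar\'e--Siegel problem for vector fields in $n$ variables. Bryuno's condition is sufficient, and for $n=2$ it is necessary by the work of Yoccoz. We give a necessary and sufficient condition in every dimension, for all non-resonant spectra in which independent exponentially small divisors do not recur at a common scale. The spectra left out have real codimension at least four in $\C^n$. For three eigenvalues not lying on a line through the origin, the condition reduces to Bryuno's, which is therefore optimal. In general it is strictly weaker, so Bryuno's condition is not necessary in any dimension $n\geq3$.
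\end{abstract}

\section{Introduction}

A holomorphic Nambu tensor of order $q\geq3$ is a holomorphic $q$-vector field which, near every point where it is non-zero, is the product of $q$ commuting vector fields. At a zero it has a linear part, and Dufour and Zung \cite{DZ} showed that linear parts fall into two types. Nondegenerate singularities of Type 1 are always analytically linearizable \cite{DZ,Zung}. Those of Type 2 involve small divisors. In the diagonalizable case their linear part is
$$
\Pi_\lambda=\frac{\partial}{\partial x_1}\wedge\dots\wedge\frac{\partial}{\partial x_{q-1}}\wedge\Lambda,
\qquad
\Lambda=\sum_{i=1}^n\lambda_iz_i\frac{\partial}{\partial z_i},
$$
on $\C^{q-1}\times\C^n$. Throughout the paper $n\geq2$ and $\lambda\in\C^n$ is {\it non-resonant}: the numbers
$$
\varepsilon(m)=\min\{1,|\la m-\lambda_1|,\dots,|\la m-\lambda_n|\}\qquad(m\in\N^n,\ |m|\geq2)
$$
are non-zero. Here $|m|=\sum m_i$. We study two properties of $\lambda$:

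(N) every germ of holomorphic Nambu tensor with linear part $\Pi_\lambda$ is holomorphically linearizable;

(V) every germ of holomorphic vector field with linear part $\Lambda$ is holomorphically linearizable.

{\bf Theorem (Bryuno \cite{Bryuno}, Dufour--Zung \cite{DZ})}.
{\it Both properties hold if
$$
B(\lambda)=\sum_{j\geq1}2^{-j}\max_{2\leq|m|\leq2^j}\log\frac1{\varepsilon(m)}<\infty .
$$}

For $n=2$ this condition is also necessary, by the theorem of Yoccoz \cite{Yoccoz} and its version for vector fields \cite{PMY}. Whether it is optimal for $n\geq3$, and what should replace it if it is not, are old questions. Property (V) is known to fail when $|m|^{-1}\log\varepsilon(m)$ is unbounded \cite{Bryuno}, and when it already fails for two of the eigenvalues. We know of no earlier necessary condition going beyond these two.

Bryuno's sum records the sizes of the small divisors. The answer also depends on their directions. A {\it mode} is a vector $a=m-e_j$ with $m\in\N^n$ and $|m|\geq2$. Its {\it size} is $|a|=\sum a_i\geq1$. It has {\it class} $j$ if $a_j=-1$, and class $0$ if it has no negative entry. We write $a^+$ for $a$ with its negative entry, if any, replaced by $0$, and we put
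$$L(a)=-\log|\la a| .$$
The mode is {\it critical} if $L(a)>\sqrt{|a|}$, and {\it primitive} if its entries are coprime. To a sequence $a_1,a_2,\dots$ of critical modes we attach the numbers
\begin{equation}\label{eq:beta}
\beta_k=L(a_k)+\max\Big\{\sum_{i<k}t_i\beta_i\ :\ t_i\geq0,\ \sum_{i<k}t_ia_i^+\leq a_k^+\Big\},
\end{equation}
where vectors are compared entry by entry. We call the sequence {\it summable} if $\sup_k\beta_k/|a_k|<\infty$. If the $a_k$ were all parallel, $\beta_k/|a_k|$ would be the Bryuno-type sum $\sum_{i\leq k}L(a_i)/|a_i|$. In general it is smaller.

A sequence is {\it lacunary} if $|a_{k+1}|>|a_k|^3$ for all large $k$. Finite sequences are lacunary and summable. We say that $\lambda$ is {\it sparse} if its primitive critical modes, arranged by increasing size, form a lacunary sequence. Finally, Siegel's majorants are defined by $\sigma(e_i)=1$ and
$$
\sigma(m)=\varepsilon(m)^{-1}\max\{\sigma(m')\sigma(m''):\ m=m'+m'',\ \ m',m''\in\N^n\setminus0\}.
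$$
Consider the two arithmetic conditions:

(S) $\sigma(m)\leq C^{|m|}$ for some constant $C$;

(D) for each class, the primitive critical modes of that class, arranged by increasing size, form a summable sequence.

Our main result is the following (see Theorems \ref{thm:necessary}, \ref{thm:sparse} and \ref{thm:Nambu}).

\begin{thm}\label{thm:main}
a) For every non-resonant $\lambda$ we have {\rm(S)} $\Rightarrow$ {\rm(V)} $\Leftrightarrow$ {\rm(N)}, and {\rm(V)} implies that every lacunary sequence of critical modes of one class is summable.

b) If $\lambda$ is sparse, then {\rm(N)}, {\rm(V)}, {\rm(S)} and {\rm(D)} are equivalent.
\end{thm}

Sparseness is a weak restriction. The non-sparse spectra have Hausdorff dimension at most $2n-4$, while those for which (V) fails have dimension at least $2n-2$ (Proposition \ref{prop:size}). For non-sparse spectra a gap remains between the two conditions in a), and we do not close it. The question about Bryuno's condition itself is answered as follows.

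\begin{thm}\label{thm:Bryuno}
a) Suppose that $n=2$, or that $n=3$ and the $\lambda_i$ do not lie on one real line through the origin. Then {\rm(V)} and {\rm(N)} hold if and only if $B(\lambda)<\infty$.

b) For every $n\geq3$ there is a non-resonant $\lambda$, real if $n=3$, with $B(\lambda)=\infty$ for which {\rm(V)} and {\rm(N)} hold.
\end{thm}

The case $n=2$ is the result of \cite{Yoccoz,PMY}, of which we obtain a new proof.

The implication (S) $\Rightarrow$ (V) is Siegel's method \cite{Siegel}, in the multi-index form used by P\"oschel \cite{Poschel}. The new part is the necessity. Its main step says that a small perturbation of $\Lambda$, given only where a nearly resonant monomial is small, is conjugate to a small perturbation defined on a much larger domain. The idea of building a counterexample by successive gluings, from the smallest scale outwards, is Yoccoz's. His gluing relies on one-dimensional uniformization, and we replace it by a nonlinear Cousin problem. Our passage from convergence to uniform bounds follows Ilyashenko \cite{Ilyashenko} and P\'erez-Marco \cite{PM}. A direction-dependent weakening of Bryuno's condition has been proposed, as a sufficient condition for diffeomorphisms of tori, by Argentieri and Corsi \cite{AC}.

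Section \ref{sec:prelim} collects the standard tools and translates summability into geometry. Section \ref{sec:extension} proves the extension theorem, and Section \ref{sec:necessary} derives the necessary condition from it. Sparse spectra and Bryuno's condition are treated in Section \ref{sec:sparse}. We return to Nambu tensors in Section \ref{sec:Type2}.

\section{Preliminaries}\label{sec:prelim}

We use the maximum norm on $\C^n$, denote the open unit polydisc by $P$, and write $\|\cdot\|_U$ for the supremum norm on $U$. A {\it perturbation} is a holomorphic vector field which is $O(|z|^2)$ at the origin. The pull-back of a vector field is $\Phi^*X=(D\Phi)^{-1}X\circ\Phi$.

For each perturbation $f$ there is a unique formal map $h_f(w)=\sum h_mw^m$, tangent to the identity, with $h_f^*(\Lambda+f)=\Lambda$. It is given by
\begin{equation}\label{eq:rec}
(\la m-\lambda_j)\,h_{m,j}=\hbox{coefficient of $w^m$ in }f_j\circ h_f\qquad(|m|\geq2).
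\end{equation}
The field $\Lambda+f$ is linearizable exactly when $h_f$ converges.

\begin{prop}\label{prop:majorant}
{\rm(S)} implies {\rm(V)}.
\end{prop}

{\it Proof}. Choose $M$ such that the moduli of the coefficients of degree $d$ of each $f_j$ have sum at most $M^d$. The equation $c=\sum_iw_i+\sum_{d\geq2}M^dc^d$ has a convergent solution $c=\sum c_mw^m$ with $c(0)=0$ and $c_m\geq0$. Since $\varepsilon\leq1$, we have $\sigma(m_1)\cdots\sigma(m_d)\leq\varepsilon(m)\sigma(m)$ whenever $m=m_1+\dots+m_d$ with $d\geq2$. Induction on (\ref{eq:rec}) now gives $|h_{m,j}|\leq\sigma(m)c_m$. $\Box$

\begin{lem}\label{lem:Baire}
Let $\mathcal B$ be a closed subspace of the space of bounded perturbations on $P$. Suppose that $h_f$ converges for every $f\in\mathcal B$. Then there are $C$ and $r_0\in(0,1]$ such that, for all $f\in\mathcal B$ with $\|f\|_P\leq1$, we have $|h_m|\leq C^{|m|}$ and $h_f^{-1}$ is holomorphic and bounded by $1$ on $r_0P$. In particular $|\la m-\lambda_j|\geq C^{-|m|}$ whenever $z^m\partial/\partial z_j\in\mathcal B$.
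\end{lem}

{\it Proof}. Each $h_m$ is a continuous polynomial in $f$ of degree less than $|m|$. By Baire's theorem, one of the closed sets $\{f:|h_m(f)|\leq C^{|m|}\ \forall m\}$ contains a ball. A polynomial of degree $d$ in one variable which is bounded by $M$ on $|t|\leq\rho\leq1$ is bounded by $M\rho^{-d}$ at $t=1$. Applying this on complex lines through the centre of the ball, we get the estimate on the unit ball, with a larger $C$. The inverse function theorem gives $r_0$. The last assertion is (\ref{eq:rec}) for $f=z^m\partial/\partial z_j$. $\Box$

Let $D$ be a bounded complete Reinhardt domain and $a$ a critical mode. The {\it cut} of $D$ by $a$ is
$$
\{z\in D:\ |z^{a^+}|<e^{-L(a)/2}\sup\nolimits_D|z^{a^+}|\}.
$$
Cutting preserves inclusions and commutes with invertible diagonal linear maps. Given a sequence $(a_k)$, let $D_0=P$, let $D_k$ be the cut of $D_{k-1}$ by $a_k$, and put
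$$\psi_k(\mu)=-2\log\sup\nolimits_{D_k}|z^\mu|\qquad(\mu\in\R_+^n).$$

\begin{lem}\label{lem:cut}
a) We have $D_k=\{z\in P:|z^{a_i^+}|<e^{-\beta_i/2}\ \hbox{for }i\leq k\}$ and
$$\psi_k(\mu)=\max\Big\{\sum_{i\leq k}t_i\beta_i:\ t_i\geq0,\ \sum_{i\leq k}t_ia_i^+\leq\mu\Big\}.$$

b) The sequence is summable if and only if the $D_k$ contain a common neighborhood of the origin. Removing finitely many initial terms does not affect summability and does not increase the $\beta_k$.

c) The function $\psi_k$ is homogeneous, superadditive, and nondecreasing in $\mu$ and in $k$. Moreover
$$\psi_k(a_k^+)\geq\psi_{k-1}(a_k^+)+L(a_k),\qquad \psi_k(\mu+e_j)\leq\psi_k(\mu)+\max_{i\leq k}\beta_i .$$
\end{lem}

{\it Proof}. The description of $D_k$ gives the formula for $\psi_k$, by linear programming duality in the variables $-2\log|z_i|$. That formula and (\ref{eq:beta}) give the description of $D_{k+1}$. This proves a) by induction, and the first assertion of b) follows. If $D_{k_0}\supset\theta P$, then the later domains contain $\theta$ times the domains of the shortened sequence. This and (\ref{eq:beta}) give the rest of b).

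Part c) is read off from a). For the last inequality, take $(t_i)$ admissible for $\mu+e_j$. It becomes admissible for $\mu$ after we lower, by a total of at most $1$, those $t_i$ for which $a_i^+$ has a non-zero $j$-th entry. $\Box$

\section{Extension of perturbations across a cut}\label{sec:extension}

Fix $\lambda$, $r\in(0,1)$ and $C_0>0$. Let $N$ be a large integer, and put
$$\eta=N^{-1/2},\qquad\delta=\exp(-N^{4/3}).$$
We call a quantity {\it moderate} if it is at most $N^{CN}$, and {\it negligible} if it is at most $\delta N^{CN}$, where $C$ depends only on $\lambda,r,C_0$. For large $N$, a negligible quantity is smaller than the inverse of a moderate one. We consider the following data.

(H1) A domain $D$ with $rP\subset D\subset NP$, defined by finitely many inequalities $|z^\mu|<c$ with $\mu\in\N^n$ and $1\leq|\mu|\leq N$.

(H2) A mode $a$ with $|a^+|=N$, whose divisor $\omega=\la a$ satisfies $e^{-C_0N}\leq|\omega|\leq1$.

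(H3) If $a$ has class $j\geq1$, we write $z=(z',y)$ with $y=z_j$. We then require $D$ to be the product of a domain in $z'$ with a disc $|y|<R$, where $1\leq R\leq N$.

Let $S=Az^{a^+}$, with $A>0$ chosen so that $\sup_D|S|=|\omega|^{-1/2}$. The constant $A$ is moderate. We define a vector field $Y$, maps $G$ and $J$, and a real function $p$ on $\C$ by
$$
\begin{array}{c|c|c}
&\hbox{class }0&\hbox{class }j\geq1\\ \hline
Y&\Lambda+\frac\omega N\,S\sum z_i\,\partial/\partial z_i&\Lambda+\omega S\,\partial/\partial y\\
G(z)&(1+S)^{-1/N}z&(z',\,y-S)\\
J(z)&z&(z',\,16y)\\
p(\zeta)&-{\rm Re}\,\zeta&|\zeta|/(12R)
\end{array}
$$
In class $0$ we have $Y(S)=\omega S(1+S)$, and in class $j$ we have $Y(S)=(\lambda_j+\omega)S$. It follows in both cases that
$$G^*\Lambda=Y,\qquad\|Y-\Lambda\|_D\leq|\omega|^{1/2}.$$
Finally let $D'=J(D\cap\{|S|<1\})$.

\begin{thm}\label{thm:extension}
Let $N\geq N_0(\lambda,r,C_0)$, and let $g$ be a perturbation on $e^\eta D'$ with norm at most $\delta$. Then there are a perturbation $f$ on $D$ with $\|f\|_D\leq2|\omega|^{1/2}$, and a germ $\Psi$ tangent to the identity, such that
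$$\Psi^*(\Lambda+f)=\Lambda+g .$$
If moreover $r\leq s\leq1$, $sP\subset D$ and $|S|\leq e^{-\sqrt N}$ on $sP$, then $\Psi$ extends to a holomorphic map $sP\to e^\eta sP$.
\end{thm}

{\it Proof}. We will glue $G^*(\Lambda+g)$, on the side where $p(S)$ is small, to $Y$ on the other side.

Let $U$ be $D$ or $D'$. The constants $c$ in the inequalities defining $U$ have moderate inverses, and the monomials have moderate gradients on $40NP$. Hence, for fixed $0\leq\theta<\theta'\leq1$, the distance from $e^{\theta\eta}U$ to the complement of $e^{\theta'\eta}U$ has a moderate inverse. Cauchy estimates between such domains therefore cost only moderate factors.

{\it Step 1: straightening with an extra time variable.} Put $Q=e^{2\eta/3}D'$ and $\Delta=\{t\in\C:|t|<6/|\omega|\}$. Let $\mathcal A$ be the Banach algebra of series $F=\sum_mF_m(t)w^m$, with $F_m$ bounded and holomorphic on $\Delta$, normed by
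$$\|F\|=\sum_m\|F_m\|_\Delta\,\sup\nolimits_Q|w^m| .$$
We look for $\Theta(w,t)=w+u(w,t)$, with $u\in\mathcal A^n$, such that
\begin{equation}\label{eq:straight}
\partial_t\Theta+D_w\Theta\cdot\Lambda=(\Lambda+g)\circ\Theta .
\end{equation}
This equation reads $\mathcal Lu=g(w+u)$, where $\mathcal L$ acts on the coefficient $u_{m,j}(t)$ as $\partial_t+c$, with $c=\la m-\lambda_j$.

Choose $t_c\in\overline\Delta$ minimizing ${\rm Re}(ct)$. The equation $(\partial_t+c)v=F$ has the solution
$$v(t)=\int_{t_c}^te^{c(t'-t)}F(t')\,dt' .$$
On the segment of integration the exponential has modulus at most $1$. So $\mathcal L$ has a right inverse on $\mathcal A^n$ of norm at most $12/|\omega|$, which is moderate, however small or large $c$ may be.

Apply Cauchy estimates to the derivatives of $g$ on $e^{5\eta/6}D'$, and then to their Taylor coefficients. Since $\sum_me^{-\eta|m|/6}$ is moderate, we obtain $\|\partial^\alpha g/\alpha!\|\leq\delta M^{|\alpha|+1}$ in $\mathcal A$, with $M$ moderate. Thus $u\mapsto g(w+u)$ is defined on the ball of radius $1/(2M)$ of $\mathcal A^n$, where its size and its Lipschitz constant are negligible. The contraction principle gives a negligible $u$ solving (\ref{eq:straight}) on $Q\times\Delta$.

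{\it Step 2: the transition map.} Let
$$V=\{z\in e^{\eta/2}D:\ p(S)<2/3\},\qquad V^0=\{z\in V:\ p(S)>1/6\}.$$
We claim that $G(V)\subset Q$. Note that $|S|$ is multiplied by $e^{\theta\sqrt N}$ under the dilation $e^{\theta\eta}$. In class $0$ we have ${\rm Re}(1+S)>1/3$ on $V$, so $G$ enlarges each coordinate by a factor at most $3^{1/N}$, and $|S\circ G|=|S/(1+S)|\leq4$. In class $j$ we have $|S|<8R\leq8N$ and $|y-S|<16R$ on $V$. The claim follows in both cases.

The map $G$ has the inverse $H(w)=(1-S(w))^{-1/N}w$ in class $0$, and $H(w)=(w',w_j+S(w))$ in class $j$. In class $0$, the real part of $1-S\circ G=1/(1+S)$ on $V$ is positive with moderate inverse. So in both classes $H$ is holomorphic, with moderate derivative and with $G\circ H=\id$, on a neighborhood of $G(V)$ whose width has a moderate inverse.

On $V^0$ there is a single-valued time function for $Y$. Using principal logarithms, put
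$$
t(z)=\frac{\log(-S)-\log(1+S)}\omega\quad\hbox{(class $0$)},\qquad
t(z)=-\frac{\log(1-y/S)}\omega\quad\hbox{(class $j$)}.
$$
In class $0$, both $-S$ and $1+S$ have positive real part on $V^0$, and $1/7\leq|S/(1+S)|\leq4$. In class $j$ we have $|y/S|<3/4$. So $t$ is holomorphic with values in $\Delta$, and a direct computation gives $Y(t)=1$. By (\ref{eq:straight}), the map $T(z)=\Theta(G(z),t(z))$ satisfies
\begin{equation}\label{eq:T}
DT\cdot Y=(\Lambda+g)\circ T\quad\hbox{on }V^0.
\end{equation}
Since $T-G$ is negligible, we can write $H\circ T=\id+\gamma$ with $\gamma$ negligible on $V^0$.

{\it Step 3: splitting the transition map.} Let $\varrho=1+\sup_{e^\eta D}|S|$, which is moderate. We use the theorem of Ohsawa and Takegoshi \cite{OT} in the following form. If $\Omega\subset\C^n\times\C$ is a bounded pseudoconvex domain on which the last coordinate has modulus less than $\varrho'$, then every $L^2$ holomorphic function on the slice where this coordinate vanishes extends holomorphically to $\Omega$. The extension multiplies the $L^2$ norm by at most $C\varrho'$, with $C$ depending only on $n$.

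Apply this to $e^{\eta/2}D\times\{1/6<p(\zeta)<2/3,\ |\zeta|<\varrho+2\}$, taking $\zeta-S(z)$ as last coordinate. We get a holomorphic map $\Gamma(z,\zeta)$ of negligible $L^2$ norm with $\Gamma(z,S(z))=\gamma(z)$. By the mean value inequality, $\Gamma$ and its first derivatives are negligible on
$$e^{\eta/3}D\times\{1/5<p(\zeta)<3/5,\ |\zeta|<\varrho+1\}.$$

Put $W=e^{\eta/4}D$, $\Sigma_1=\{p<1/2,\ |\zeta|<\varrho\}$ and $\Sigma_2=\{p>1/4,\ |\zeta|<\varrho\}$. Every bounded holomorphic $F$ on $W\times(\Sigma_1\cap\Sigma_2)$ is a difference $F_1-F_2$, with $F_i$ bounded and holomorphic on $W\times\Sigma_i$. Indeed, let $\chi(\zeta)$ be a fixed smooth function of $p(\zeta)$, equal to $0$ for $p\leq0.3$ and to $1$ for $p\geq0.45$. Let $v$ be the Cauchy transform in $\zeta$ of $F\,\partial\chi/\partial\bar\zeta$, and take
$$F_1=\chi F-v,\qquad F_2=(\chi-1)F-v .$$
We subtract from both $F_i$ the $1$-jet of $F_1(\cdot,0)$ at the origin, so that $F_1(z,S(z))=O(|z|^2)$. The resulting operator $F\mapsto(F_1,F_2)$ is linear and has moderate norm.

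With this operator, the contraction principle solves
$$
u_1-u_2=\Gamma\big(z+u_2,\ \zeta+S(z+u_2)-S(z)\big)\quad\hbox{on }W\times(\Sigma_1\cap\Sigma_2),
$$
with $u_i$ holomorphic and negligible on $W\times\Sigma_i$. For the right side is defined when $\|u_2\|$ is below the inverse of a suitable moderate number, and its size and Lipschitz constant are then negligible.

Let $V_i=\{z\in W:S(z)\in\Sigma_i\}$ and $\varphi_i(z)=z+u_i(z,S(z))$ on $V_i$. Then $\varphi_1$ fixes the origin and is tangent to the identity there. Setting $\zeta=S(z)$ above gives $\varphi_1=(\id+\gamma)\circ\varphi_2$, that is,
\begin{equation}\label{eq:glue}
G\circ\varphi_1=T\circ\varphi_2\quad\hbox{on }V_1\cap V_2 .
\end{equation}

{\it Step 4: gluing.} The sets $D\cap\{p(S)<0.4\}$ and $D\cap\{p(S)>0.35\}$ cover $D$. By Cauchy estimates, $D\varphi_1-I$ is negligible on the first and $D\varphi_2-I$ on the second. Define
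$$X=(G\circ\varphi_1)^*(\Lambda+g)\ \hbox{ on the first set},\qquad X=\varphi_2^*Y\ \hbox{ on the second}.$$
The two definitions agree on the intersection, by (\ref{eq:T}) and (\ref{eq:glue}). Since $G^*(\Lambda+g)=Y+(DG)^{-1}g\circ G$, the difference $X-Y$ is negligible on both sets. Hence $f=X-\Lambda$ is a perturbation with $\|f\|_D\leq2|\omega|^{1/2}$. We take for $\Psi$ the inverse of the germ $G\circ\varphi_1$.

Under the additional hypothesis, $|S|\leq e^{-3\sqrt N/4}$ on $e^{\eta/4}sP$. This polydisc therefore lies in $V_1$, and on it $G\circ\varphi_1-\id=O(e^{-3\sqrt N/4})$. That is much smaller than the gap, at least $r\eta/4$, between $sP$ and its boundary. So the inverse $\Psi$ is holomorphic on $sP$, with values in $e^{\eta/4}sP$. $\Box$

\section{A necessary condition for linearization}\label{sec:necessary}

No sparseness is assumed in this section.

\begin{thm}\label{thm:necessary}
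If {\rm(V)} holds, then every lacunary sequence of critical modes of one class is summable.
\end{thm}

{\it Proof}. Apply Lemma \ref{lem:Baire} to the space of all bounded perturbations on $P$. It gives $r_0$, and a constant $C_0$ with $|\la a|\geq e^{-C_0|a^+|}$ for every mode $a$. Put $r=r_0/2$.

By Lemma \ref{lem:cut} we may drop initial terms of the sequence $(a_k)$. So we assume that $|a_{k+1}|>|a_k|^3$ for all $k$, and that $|a_1|$ is large in terms of $\lambda,r,C_0$. Put
$$N_k=|a_k^+|,\quad\eta_k=N_k^{-1/2},\quad\omega_k=\la{a_k},\quad s_k=r\exp\Big(2\sum_{i\geq k}\eta_i\Big)\leq r_0 .$$
Because the modes are critical and lacunary,
\begin{equation}\label{eq:gap}
2|\omega_{k+1}|^{1/2}\leq\exp(-N_k^{4/3}).
\end{equation}

Let $E_0=P$. Given $E_{k-1}$, let $S_k$ be the positive multiple of $z^{a_k^+}$ whose supremum on $E_{k-1}$ is $|\omega_k|^{-1/2}$, and put
$$E_k=e^{\eta_k}J(E_{k-1}\cap\{|S_k|<1\}).$$
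Then $E_k=e^{\eta_1+\dots+\eta_k}J^kD_k$, where the $D_k$ are the successive cuts of $P$. We claim that for every $k$
\begin{equation}\label{eq:claim}
|S_k|\leq e^{-\sqrt{N_k}}\quad\hbox{on }s_{k+1}P .
\end{equation}
If this holds up to the index $k$, then $E_k\supset s_{k+1}P$. So the claim implies that all the $D_k$ contain $(r/2)P$. (In class $j\geq1$ the map $J$ only affects $y$, in which $D_k$ is the unit disc.) By Lemma \ref{lem:cut}, this will prove the theorem.

Suppose that $K$ is the first index for which (\ref{eq:claim}) fails. For $k\leq K$, the pair $(E_{k-1},a_k)$ satisfies (H1)--(H3) with $N=N_k$. Let $Y_K$ and $G_K$ be the model field and the map attached to $(E_{K-1},a_K)$, and put $g_{K-1}=Y_K-\Lambda$.

We apply Theorem \ref{thm:extension} for $k=K-1,\dots,1$ in turn. At stage $k$ we have a perturbation $g_k$ on $E_k$ of norm at most $2|\omega_{k+1}|^{1/2}$, which is small enough by (\ref{eq:gap}). We obtain a perturbation $g_{k-1}$ on $E_{k-1}$ of norm at most $2|\omega_k|^{1/2}$, and a germ $\Psi_k$ with $\Psi_k^*(\Lambda+g_{k-1})=\Lambda+g_k$. By (\ref{eq:claim}), $\Psi_k$ maps $s_{k+1}P$ holomorphically into $s_kP$.

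The last perturbation $g_0$ has norm at most $1$ on $P$. Therefore
$$\Phi=h_{g_0}^{-1}\circ\Psi_1\circ\dots\circ\Psi_{K-1}$$
is holomorphic and bounded by $1$ on $s_KP$. It is tangent to the identity and $\Phi^*\Lambda=Y_K$. By uniqueness of the formal linearization, $\Phi=G_K$ near the origin.

On the other hand, (\ref{eq:claim}) fails for $K$ and $s_K=e^{2\eta_K}s_{K+1}$. So $S_K$ takes on $s_KP$ every value of modulus at most $e^{\sqrt{N_K}}$. In class $0$, the map $G_K=(1+S_K)^{-1/N_K}z$ is unbounded along the segment from the origin to a point where $S_K=-1$. In class $j$, its component $y-S_K$ is not bounded by $1$. Both cases give a contradiction. $\Box$

\section{Sparse spectra}\label{sec:sparse}

\begin{thm}\label{thm:sparse}
For sparse $\lambda$, the conditions {\rm(S)}, {\rm(V)} and {\rm(D)} are equivalent.
\end{thm}

{\it Proof}. By Proposition \ref{prop:majorant} and Theorem \ref{thm:necessary}, only (D) $\Rightarrow$ (S) remains. The argument refines the counting lemmas of Siegel and Bryuno.

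Let $a_1,a_2,\dots$ be all the primitive critical modes, by increasing size, and let $L_k=L(a_k)$. Dividing a critical mode by the greatest common divisor of its entries gives a critical mode. So every critical mode is a positive integer multiple of some $a_k$. By (D) there is $C_1\geq1$ such that $\beta_k\leq C_1|a_k^+|$, where $\beta_k$ is computed within the class of $a_k$. In particular $L_k\leq2C_1|a_k|$. We fix an index $k_0$, large in terms of $\lambda$ and $C_1$.

{\it Trees and pieces.} Consider rooted binary trees with $m_i$ leaves of colour $i$, and call the other vertices {\it nodes}. For a node $\nu$, let $m(\nu)\in\N^n$ count the leaves below $\nu$ by colour. Then $\log\sigma(m)$ is the maximum over such trees of
$$\mathcal W=\sum_\nu\log\frac1{\varepsilon(m(\nu))}.$$
Fix a tree. Give each node a colour $j$ which minimizes $|\la{m(\nu)}-\lambda_j|$, and put $a(\nu)=m(\nu)-e_j$.

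A connected set $U$ of nodes has a top node, of colour $j(U)$ say, and $\#U+1$ vertices hanging from it. Let $\mu(U)\in\N^n$ count these vertices by colour, and put $b(U)=\mu(U)-e_{j(U)}$. This is a mode of size $\#U$. It is additive when $U$ is divided into connected sets. It equals the mode $a(\nu)$ of the top node minus the modes of the hanging nodes.

For $\ell\geq10$, mark the nodes with $\varepsilon(m(\nu))<e^{-\ell}$, and cut the edge above each marked node. This divides the nodes into connected {\it $\ell$-pieces}. Call a piece $U$ {\it small} if its top is marked and $\#U<\ell^2/4$. For a small piece,
$$|\la{b(U)}|<(\#U+2)e^{-\ell}\leq e^{-\ell/2},$$
so $b(U)$ is critical. It is thus a multiple of some $a_k$ with
\begin{equation}\label{eq:level}
|a_k|<\ell^2/4,\qquad L_k>\ell/2 .
\end{equation}
Let $q_k(\ell)$ be the number of small $\ell$-pieces belonging to $a_k$. The number of marked nodes is at most $4|m|/\ell^2+\sum_kq_k(\ell)$, and $\mathcal W$ is the integral of the number of marked nodes over $\ell>0$.

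We have $q_k(\ell)\leq|m|/|a_k|$, and $q_k(\ell)=0$ for $\ell\geq2L_k$. For $k\geq k_0$, choose $\ell_k\in[\,|a_k|^{2/3},4C_1|a_k|\,]$ maximizing $q_k$ on this interval. Since $\sum|a_k|^{-1/3}<\infty$, we get
\begin{equation}\label{eq:W}
\mathcal W\leq C|m|+2\sum_{k\geq k_0}L_k\,q_k(\ell_k),
\end{equation}
with $C$ independent of the tree. By lacunarity the $\ell_k$ increase. By lacunarity and (\ref{eq:level}), every small $\ell_k$-piece belongs to $a_k$.

{\it Estimate for one class.} Keep only the $a_k$ with $k\geq k_0$ in one given class, and renumber them from $1$, together with $L_k$, $\ell_k$ and $q_k$. Let $\beta_k$ and $\psi_k$ refer to this sequence, and put $M_k=\max_{i\leq k}\beta_i$, with $M_0=0$. Then
$$M_k\leq2C_1|a_k|,\qquad2M_{k-1}\leq L_k,\qquad\psi_k(\mu)\leq C_1|\mu| .$$
The middle inequality holds because $L_k>|a_k|^{1/2}$ and $k_0$ is large. In class $j\geq1$ the function $\psi_k$ does not depend on the $j$-th entry, which we then allow to be negative.

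For a connected union $U$ of $\ell_k$-pieces, put
$$w_k(U)=\sum_{i\leq k}L_i\cdot\#\{\hbox{small $\ell_i$-pieces contained in }U\}.$$
We prove by induction on $k$ that
\begin{equation}\label{eq:ind}
w_k(U)\leq2\psi_k(\mu(U))+c_k\,\#U,\qquad c_k=16C_1\sum_{i\leq k}|a_i|^{-1/3}.
\end{equation}
We start from $w_0=\psi_0=c_0=0$. Divide $U$ into its $\ell_k$-pieces $U_\alpha$. Each is a connected union of $\ell_{k-1}$-pieces. If $U_\alpha$ is small, then $b=b(U_\alpha)$ is a multiple of $a_k$, and Lemma \ref{lem:cut} c) gives
$$w_k(U_\alpha)\leq2\psi_{k-1}(b)+2M_{k-1}+L_k+c_{k-1}\#U_\alpha\leq2\psi_k(b)+c_{k-1}\#U_\alpha .$$
If $U_\alpha$ is not small, then $w_k(U_\alpha)\leq2\psi_k(\mu(U_\alpha))+c_{k-1}\#U_\alpha$.

We add these inequalities and use superadditivity. The sum of the arguments of $\psi_k$ is at most $\mu(U)$ plus one basis vector for each non-small piece other than the top one. Such a piece has a marked top, and so has at least $|a_k|^{4/3}/4$ nodes. Removing the extra basis vectors therefore costs at most $2M_k\cdot4|a_k|^{-4/3}\#U$. This proves (\ref{eq:ind}).

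Take for $U$ the set of all nodes, for which $\mu(U)=m$. Then (\ref{eq:ind}) gives $\sum_kL_kq_k(\ell_k)\leq(2C_1+\sup_kc_k)|m|$. Summing over the $n+1$ classes and using (\ref{eq:W}), we obtain (S). $\Box$

\begin{prop}\label{prop:size}
The non-sparse spectra have Hausdorff dimension at most $2n-4$ in $\C^n$, and the real ones at most $n-2$ in $\R^n$. The non-resonant spectra for which {\rm(V)} fails have dimension at least $2n-2$, respectively $n-1$.
\end{prop}

{\it Proof}. If $\lambda$ is not sparse, there are infinitely many pairs of linearly independent critical modes with $|a|\leq|b|\leq|a|^3$. Some $2\times2$ minor of $(a,b)$ is a non-zero integer. So $\lambda$ is within $C|a|^3e^{-\sqrt{|a|}}$ of the subspace $\la a=\la b=0$, which has codimension two. The number of pairs with given $|a|$ is polynomial in $|a|$, and the upper bounds follow by covering.

For the lower bounds, fix a negative irrational ratio $\lambda_1/\lambda_2$ for which (V) fails in dimension two. It then fails for every non-resonant choice of the other eigenvalues. $\Box$

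We now prove Theorem \ref{thm:Bryuno} for the property (V). Its equivalence with (N) is shown in the next section.

{\it Proof of Theorem \ref{thm:Bryuno} a)}. The hypothesis says that the kernel of $u\mapsto\la u$ on $\R^n$ has dimension at most one. Assume (V), and let $(a_k)$ be the primitive critical modes. Since
$$\max_{2\leq|m|\leq2^j}\log\frac1{\varepsilon(m)}\leq2^{j/2}+\sum_{|a_k|\leq2^j}L(a_k),$$
it suffices to show that $\sum L(a_k)/|a_k|<\infty$. We may suppose that there are infinitely many $a_k$.

Each $a_k$ is within $Ce^{-\sqrt{|a_k|}}$ of the kernel. So the kernel is spanned by a vector $u\geq0$ with $\sum u_i=1$, and $a_k=|a_k|u+O(e^{-\sqrt{|a_k|}})$. For large $k$, the integer vector $a_k$ therefore has class $0$ and the same support as $u$. The $2\times2$ minors of $(a_k,a_{k+1})$ are $O(|a_{k+1}|e^{-\sqrt{|a_k|}})$, and one of them is a non-zero integer. Hence the sequence is lacunary. After dropping its first terms, it is summable by Theorem \ref{thm:necessary}.

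We also have $a_{k+1}/|a_{k+1}|\geq(1-\theta_k)\,a_k/|a_k|$ with $\theta_k=Ce^{-\sqrt{|a_k|}}$. So (\ref{eq:beta}) gives
$$\frac{\beta_{k+1}}{|a_{k+1}|}\geq(1-\theta_k)\frac{\beta_k}{|a_k|}+\frac{L(a_{k+1})}{|a_{k+1}|}.$$
As $\beta_k/|a_k|$ is bounded and $\sum\theta_k<\infty$, the series $\sum L(a_k)/|a_k|$ converges. The converse is Bryuno's theorem. $\Box$

Part b) follows from the next example.

{\bf Example}. Let $\tau=(1+\sqrt5)/2$, and let $F_i$ be the Fibonacci numbers, so that $\tau F_i-F_{i+1}=\tau^{-i}$ for odd $i$. Put $n_1=3$, $n_{k+1}=2F_{n_k}+1$, and
$$
\lambda=\Big(1,\ -\tau,\ \sum_k\tau^{-n_k}\Big),\qquad
a_k=\Big(\sum_{i\leq k}F_{n_i+1},\ \sum_{i\leq k}F_{n_i},\ 1\Big).
$$
Then $\omega_k=\la{a_k}=\sum_{i>k}\tau^{-n_i}$. Up to bounded factors, $L(a_k)$ is equal to $|a_k|$, and $|a_{k+1}|$ to $1/\omega_k$. In particular the terms of Bryuno's series do not tend to zero.

Let $b$ be an integer vector of norm $\|b\|$ which is not a multiple of $a_k$. Then $b-b_3a_k$ is non-zero and has third entry $0$. Since $\tau$ is a quadratic irrational,
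$$|\la b|\geq\frac c{\|b\|\,|a_k|}-\|b\|\,\omega_k .$$
Letting $k\to\infty$ shows that $\lambda$ is non-resonant. For large $\|b\|$, take the least $k$ with $\|b\|\leq\omega_k^{-1/3}$. Then $|a_k|\leq C\|b\|^3$, and so $|\la b|\geq c'\|b\|^{-4}$ unless $b$ is a multiple of $a_k$. Thus, with finitely many exceptions, the primitive critical modes are the $a_k$, and $\lambda$ is sparse.

The third entry of each $a_k$ is $1$, so the constraint in (\ref{eq:beta}) forces $\sum t_i\leq1$. Therefore $\beta_k\leq\sum_{i\leq k}L(a_i)=O(|a_k|)$. Condition (D) holds, and hence so does (V), although $B(\lambda)=\infty$.

For $n>3$, append eigenvalues with distinct imaginary parts in $(1,2)$. The divisor of any mode involving them has imaginary part bounded away from $0$. So only finitely many critical modes are added, and the conclusion is the same.

\section{Nambu singularities of Type 2}\label{sec:Type2}

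\begin{thm}\label{thm:Nambu}
For every non-resonant $\lambda$ and every $q\geq3$, the properties {\rm(N)} and {\rm(V)} are equivalent.
\end{thm}

{\it Proof}. Write $\partial_x=\partial/\partial x_1\wedge\dots\wedge\partial/\partial x_{q-1}$. Assume (V), and let $\Pi$ have linear part $\Pi_\lambda$. By non-resonance, the $\lambda_i$ and their sum are non-zero. Under these hypotheses, Theorem 6.1 of \cite{DZ}, whose proof also applies in the holomorphic category, gives coordinates in which
$$\Pi=u\,\partial_x\wedge X .$$
Here $u$ is a unit and $X$ is a vector field in the variables $z$ alone. The linear part of $X$ is conjugate to a non-zero multiple of $\Lambda$. After moving this constant into $u$, we may take $X=\Lambda$ by (V). Replacing $x_1$ by $\int_0^{x_1}dx_1/u$ then turns $\Pi$ into $\Pi_\lambda$.

Conversely, assume (N), and let $X=\Lambda+f$. Some local biholomorphism $\Phi$ carries the Nambu tensor $\partial_x\wedge X$ to $\Pi_\lambda$. It preserves the zero set $\{z=0\}$. So the $z$-component of $\Phi(0,z)$ is a local biholomorphism $\phi$ of $(\C^n,0)$. Away from the origin, $\phi_*X$ is a non-zero multiple of $\Lambda$. By Hartogs' theorem, $\phi_*X=u\Lambda$ for a unit $u$. Composing $\phi$ with $D\phi(0)^{-1}$, we may suppose that $\phi$ is tangent to the identity and that $u(0)=1$.

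Let $v$ be the formal solution of $\Lambda v=1/u-1$ with $v(0)=0$. Then $u\Lambda(z_ie^{\lambda_iv})=\lambda_iz_ie^{\lambda_iv}$. So the components of $h_f^{-1}$ are $(z_ie^{\lambda_iv})\circ\phi$, and it remains to see that $v$ converges.

Suppose first that $f$ lies in the space $\mathcal B$ of bounded perturbations of the form $F(z)\,z_1\partial/\partial z_1$. Then the second component of $h_f^{-1}$ is $z_2$. The formal series $e^{\lambda_2v\circ\phi}=z_2/\phi_2$ is thus a quotient of convergent series, so it converges, and so does $v$. Hence Lemma \ref{lem:Baire} applies to $\mathcal B$. It gives
$$|\la a|\geq C^{-|a|-1}\qquad\hbox{for all }a\in\N^n\setminus0 .$$
With this bound, $v$ converges for every unit $u$. Therefore $h_f$ converges for every $f$. $\Box$

This completes the proofs of Theorems \ref{thm:main} and \ref{thm:Bryuno}.

{\it Remark}. Sparseness is used to apply Theorem \ref{thm:extension} to one mode at a time, the later modes being negligible by (\ref{eq:gap}). To decide whether (S) is necessary for all non-resonant $\lambda$ by this method, one would need an extension theorem for several independent modes with comparable divisors.

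\end{document}
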